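\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\olC}{\widehat{\mathbb{C}}}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title{Puzzles and density of hyperbolicity for most rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the proportion of rational maps of degree $d$ that are limits of hyperbolic maps tends to one as $d\to\infty$. We also construct puzzles on an open set of asymptotically full volume which contains every postcritically finite map. On this set, every invariant line field comes from a polynomial or from a flexible Latt\`es map.
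\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Rat_d$ be the space of rational maps $f:\olC\to\olC$ of degree $d\ge2$. A map is \emph{hyperbolic} if all its critical orbits converge to attracting cycles, and \emph{postcritically finite} if all of them are finite. The density conjecture, which goes back to Fatou, says that hyperbolic maps are dense in $\Rat_d$. It would follow if flexible Latt\`es maps were the only maps with an invariant line field on the Julia set \cite{MSS,MS}.

For polynomials, the main tool for these questions is the puzzle cut out by external rays \cite{Hu,KS}. A general rational map has no such rays. Finding a substitute is one purpose of the combinatorial theory asked for in \cite[Problem 5.5]{Mc1}.

We recall what is known. Puzzles and rigidity theorems are available for special families, such as Newton maps \cite{DS,RYZ} and McMullen maps \cite{QWY}, where one starts from rays in attracting basins. For postcritically finite maps, invariant graphs of iterates were found in \cite{BM,CFP} when the Julia set is the sphere, in \cite{GHMZ} when it is a carpet, and by Cui, Gao and Zeng \cite{CGZ1,CGZ2} in general. These graphs pass through postcritical points, so there is no reason for them to survive a perturbation. Rees \cite{Re2} studied Markov partitions that do persist, near certain geometrically finite maps.

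From the point of view of measure, Rees \cite{Re1} and Aspenberg \cite{As} found sets of non-hyperbolic maps of positive volume. Astorg, Gauthier, Mihalache and Vigny \cite{AGMV} showed that the support of the bifurcation measure, which consists of limits of hyperbolic maps, has positive volume. These constructions take place near special parameters and do not estimate what proportion of $\Rat_d$ they cover.

We measure proportions by the rotation invariant Fubini--Study volume. Write $f=P/Q$, and give the polynomials of degree at most $d$ the Hermitian norm in which the monomials $\binom dk^{1/2}z^k$ are orthonormal. The \emph{volume} on $\Rat_d\subset\mathbb P^{2d+1}$ is the associated Fubini--Study measure of total mass one. Our first result is the following.

\begin{theorem}\label{thm:density}
There are constants $C,\alpha>0$ such that, outside a subset of $\Rat_d$ of volume at most $Cd^{-\alpha}$, every rational map has Julia set $\olC$ and is a limit of hyperbolic postcritically finite maps.

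In particular, the volume of the closure of the set of hyperbolic maps tends to $1$ as $d\to\infty$.
\end{theorem}

The second result holds in every degree, and for all maps in an open set. By a \emph{small filled Julia set} of $f$ we mean the connected filled Julia set of a polynomial-like restriction of an iterate of $f$.

\begin{theorem}\label{thm:rigid}
For each $d\ge2$ there is an open set $\mc P_d\subset\Rat_d$ with the following properties.
\begin{enumerate}
\item $\mc P_d$ contains every postcritically finite map and every Collet--Eckmann map, and its volume is at least $1-Cd^{-\alpha}$.
\item Each $f\in\mc P_d$ has finitely many small filled Julia sets $K_1,\dots,K_m$, possibly none, such that every invariant line field of $f$ is supported on $\bigcup_{n,i}f^{-n}(K_i)$, unless $f$ is a flexible Latt\`es map.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:fatou}
If $f\in\mc P_d$ is structurally stable but not hyperbolic, then a renormalization of $f$ is hybrid equivalent to a polynomial with an invariant line field on its Julia set. Hence, if no polynomial carries such a line field, then hyperbolic maps are dense in $\mc P_d$.
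\end{corollary}

Thus near every postcritically finite map the rigidity problem for rational maps reduces to the one for polynomials. Renormalizable maps do occur there, since copies of Mandelbrot sets are dense in the bifurcation locus \cite{Mc3}. We do not prove the density conjecture in any fixed degree, and our exponent $\alpha$ is very small.

Theorem \ref{thm:rigid} begins with the mechanism behind the invariant graphs of \cite{BM,CGZ1}: pullbacks under a high iterate are much smaller than the sets we start from. However, we surround the critical values instead of joining them. This needs only one inequality for one iterate, which is stable under perturbation. The resulting puzzle is bounded by a compact invariant set that need not be a finite graph. It is a \emph{nice couple} in the sense of Rivera-Letelier \cite{Ri,PR}, who constructed such couples for individual weakly hyperbolic maps. We analyse it by the box mapping method \cite{KS,CDKS,DS}, which reduces the hardest case to the theorems of \cite{QY,KS,YZ} on Cantor Julia sets.

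For Theorem \ref{thm:density}, there is no special parameter to perturb, and the number of critical orbits grows with $d$. We use the randomness of the coefficients to control a bounded initial segment of all $2d-2$ orbits. After that we exclude parameters in the tradition of \cite{BC,Ts,GS}, with all losses polynomial in $d$. Expansion is obtained from degree bounds, as in \cite{PRo}. The last step follows the scheme of \cite{AGMV}: the surviving critical orbits can be moved independently, by the argument of Makienko and Levin \cite{Ma,Le}, and so can all be closed up.

In \S\ref{sec:pre} we collect the known results that we use. In \S\ref{sec:adm} we define admissible and tame maps, and deduce the results above from Theorems \ref{thm:open}--\ref{thm:approx}. The puzzle is built in \S\ref{sec:puzzle} and studied in \S\ref{sec:fibers}. In \S\ref{sec:random} and \S\ref{sec:exclusion} we show that most maps are tame. In \S\ref{sec:approx} we approximate tame maps by hyperbolic ones.

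\medskip
\noindent\textbf{Notation.}

$\bullet$ Distances, disks $D(x,r)$ and norms $\|f'(x)\|$ refer to the metric $|dz|/(1+|z|^2)$. A \emph{chart at $x$} is a rotation of $\olC$ taking $x$ to $0$.

$\bullet$ $\mc J_f$ is the Julia set, and $\mc C=\mc C(f)$ is the set of critical points.

$\bullet$ A \emph{pullback of depth $k$} of a domain $D$ is a component $W$ of $f^{-k}(D)$. Its \emph{degree} is that of $f^k:W\to D$.

$\bullet$ $C$ denotes a positive constant independent of $d$, which may change from line to line.

\section{Preliminaries}\label{sec:pre}

\subsection{Pullbacks}

\begin{lemma}\label{lem:basic}
Let $0<r<\rho\le1$.
\begin{enumerate}
\item Let $W$ be a simply connected pullback of $D(y,\rho)$ of degree at most $\Delta$, and let $W'\subset W$ be a pullback of $D(y,r)$ of the same depth. Then $W'$ is surrounded in $W$ by an annulus of modulus at least $(2\pi\Delta)^{-1}\log(\rho/r)$. A set surrounded by an annulus of modulus $m$ inside a disk of radius $\rho$ has diameter at most $C\rho e^{-2\pi m}$.
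\item Let $W\ni x$ be a univalent pullback of $D(f^k(x),r)$ of depth $k$, with $\diam W\le1$. Put $\lambda=\|(f^k)'(x)\|$. Then $\lambda\ge r/(2\diam W)$ and $W\supset D(x,r/8\lambda)$.
\item Let $D$ be simply connected and let $W$ be a component of $f^{-1}(D)$. If each Jordan curve in $W$ bounds a domain $G$ on which $f$ omits some point of $\olC\setminus D$, then $W$ is simply connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) consists of standard modulus estimates, and (2) follows from the theorems of Schwarz and Koebe. In (3), the connected set $\olC\setminus D$ misses $\partial f(G)$ and is not contained in $f(G)$. So $f(G)\subset D$, and $G\subset W$.
\end{proof}

\subsection{Line fields}

An \emph{invariant line field} of $f$ is a measurable Beltrami differential $\mu$ with $f^*\mu=\mu$, such that $|\mu|=1$ on a subset of $\mc J_f$ of positive area and $\mu=0$ elsewhere. A point $x\in\mc J_f$ is \emph{conical} if there are $r>0$ and $\Delta$ such that, for infinitely many $k$, the pullback of $D(f^k(x),r)$ of depth $k$ containing $x$ has degree at most $\Delta$.

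\begin{theorem}\label{thm:known}
The following statements hold.
\begin{enumerate}
\item \textup{(\cite{Ha}; see also \cite[\S3.5]{Mc2})} If the support of an invariant line field meets the set of conical points in positive area, then $f$ is a flexible Latt\`es map.
\item \textup{(\cite{DH,LV})} Let $Q_1,\dots,Q_s\Subset P$ be Jordan domains with analytic boundaries, the $Q_i$ having disjoint closures. Let $T:\bigcup Q_i\to P$ be holomorphic and proper on each $Q_i$, of total degree at least two. Near its set $K(T)$ of non-escaping points, $T$ is conjugate to a polynomial near its filled Julia set, by a quasiconformal map which is conformal almost everywhere on $K(T)$.
\item \textup{(\cite{QY,KS})} If no component of the filled Julia set of a polynomial is periodic and contains a critical point, then the filled Julia set is a Cantor set.
\item \textup{(\cite{YZ})} A rational map with a Cantor Julia set has no invariant line field.
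\item \textup{(\cite{MSS,MS})} Structurally stable maps are dense in $\Rat_d$ and are not Latt\`es maps. Those that are not hyperbolic have an invariant line field.
\end{enumerate}
\end{theorem}

\section{Admissible maps and proofs of the main results}\label{sec:adm}

Here we state four theorems, to be proved in the later sections, and derive the results of the introduction from them.

\begin{definition}[Admissible maps]\label{def:adm}
A map $f\in\Rat_d$ is \emph{admissible at scale} $\epsilon\in(0,1/10)$ if there are an integer $n\ge1$ and a compact set $X\supset\mc J_f$ with $f^{-1}(X)\subset X$ such that, for every $x\in X$:
\begin{itemize}
\item[(A.1)] the components of $f^{-n}(D(x,\epsilon))$ have diameter at most $\delta:=\epsilon/(100dn)$;
\item[(A.2)] if $D\subset D(x,\epsilon)$ is a simply connected domain, then so is every component of $f^{-n}(D)$.
\end{itemize}
We let $\mc P_d$ be the interior of the set of maps that are admissible at some scale.
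\end{definition}

Call $f$ \emph{shrinking} if for some $r>0$ the pullbacks of depth $n$ of the disks $D(x,r)$, $x\in\mc J_f$, have diameter $o(1/n)$, uniformly in $x$. Postcritically finite maps and Collet--Eckmann maps are shrinking, with an exponential rate \cite{PRS}.

\begin{theorem}\label{thm:open}
Let $f_0$ be shrinking. For every sufficiently small $\epsilon>0$, all maps in some neighborhood of $f_0$ are admissible at scale $\epsilon$.
\end{theorem}

\begin{theorem}\label{thm:line}
If $f$ is admissible at scale $\epsilon$, then the conclusion of Theorem \ref{thm:rigid}(2) holds, with $\diam K_i<\epsilon$.
\end{theorem}

\begin{definition}[Tame maps]
A map $f$ is \emph{tame} if its critical points are simple, the points $f^k(c)$ with $k\ge0$ and $c\in\mc C$ are pairwise distinct, and there are $\rho,\gamma>0$ such that for all large $n$ and all $c\in\mc C$:
\begin{itemize}
\item[(T.1)] every pullback of depth $n$ of a disk of radius $\rho$ has diameter at most $e^{-\sqrt n}$;
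\item[(T.2)] $\dist(f^n(c),\mc C)\ge n^{-\gamma}$;
\item[(T.3)] the disk $D(f^n(c),e^{-\gamma\log^2n})$ pulls back univalently to $f(c)$ under $f^{n-1}$.
\end{itemize}
\end{definition}

A tame map is shrinking. It has no Fatou point, since (T.1) rules out equicontinuity of the iterates.

\begin{theorem}\label{thm:volume}
There are $C,\alpha>0$ such that the tame maps in $\Rat_d$ have volume at least $1-Cd^{-\alpha}$.
\end{theorem}

\begin{theorem}\label{thm:approx}
Every tame map is a limit of maps whose critical points are all periodic.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:density} and \ref{thm:rigid}]
A map whose critical points are all periodic is hyperbolic and postcritically finite. So Theorem \ref{thm:density} follows from Theorems \ref{thm:volume} and \ref{thm:approx}. By Theorem \ref{thm:open}, the set $\mc P_d$ contains all shrinking maps. Together with Theorem \ref{thm:volume}, this gives Theorem \ref{thm:rigid}(1). Statement (2) is Theorem \ref{thm:line}.
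\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fatou}]
By Theorem \ref{thm:known}(5), the map $f$ has an invariant line field and is not a Latt\`es map. So the support of the line field meets some $K_i$ in positive area, necessarily within $\partial K_i$. Straightening carries it to an invariant line field of a polynomial. The last assertion follows from the density of structurally stable maps.
\end{proof}

\section{Existence of puzzles}\label{sec:puzzle}

\begin{proof}[Proof of Theorem \ref{thm:open}]
Let $r$ be as in the definition of shrinking. The map $f_0$ has no parabolic cycle, since a small attracting petal would lie in pullbacks of $D(x,r)$ of arbitrarily large depth, $x$ being the parabolic point. It has no rotation domain, since the preimages within that domain of a small disk near its boundary do not shrink. So the Fatou set is a union of attracting basins.

By taking a high preimage of a trapping neighborhood of the attracting cycles, we get a compact subset $E$ of the Fatou set, possibly empty, with the following properties: $f_0(E)\subset\operatorname{int}E$, and $X:=\olC\setminus\operatorname{int}E$ lies within distance $r/2$ of $\mc J_{f_0}$. For $f$ near $f_0$ we still have $f(E)\subset\operatorname{int}E$. Hence $f^{-1}(X)\subset X$ and $\mc J_f\subset X$.

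Choose $\ell>0$ such that every $f$ near $f_0$ maps each disk of radius $\ell$ into a hemisphere. If $\epsilon<r/4$ is small, all pullbacks under $f_0$ of the disks $D(x,2\epsilon)$, $x\in X$, have diameter less than $\ell$. This holds for large depths by shrinking, and for the finitely many others by the choice of $\epsilon$. Next choose $n$ such that those of depth $n$ have diameter at most $\epsilon/(100dn)$.

Let $f$ be close to $f_0$ and $k\le n$. Then each component of $f^{-k}(D(x,\epsilon))$ lies in a component of $f_0^{-k}(D(x,2\epsilon))$. This gives (A.1). Applying Lemma \ref{lem:basic}(3) $n$ times gives (A.2).
\end{proof}

Until the end of \S\ref{sec:fibers}, let $f$ be admissible, with $\epsilon,n,X,\delta$ as in Definition \ref{def:adm}. Put $g=f^n$. Let $S$ be the set of critical values of $g$ at distance less than $2\delta$ from $X$. Then $\#S<2dn$.

\begin{proposition}\label{prop:puzzle}
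There are finitely many disjoint disks $\wh V_i$ of diameter less than $\epsilon$, and simply connected domains $V_i\subset\wh V_i$, whose unions $\wh V$ and $V$ satisfy:
\begin{enumerate}
\item $V$ contains the $2\delta$-neighborhood of $S$, and $\wh V_i$ contains the $2\delta$-neighborhood of $V_i$;
\item $g^k(\partial V)\cap\wh V=\emptyset$ for all $k\ge1$;
\item for $k\ge1$, every component of $g^{-k}(\wh V)$ meets $X$ and has diameter at most $\delta$;
\item all pullbacks under $g$ of simply connected subdomains of $\wh V$ are simply connected.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the disks $D(s,10\delta)$, $s\in S$. Whenever two disks have intersecting closures, replace them by one disk that contains both and whose radius is at most the sum of their radii. We end with disks $B_i$ with disjoint closures and radii at most $20dn\delta=\epsilon/5$. Let $B_i(t)$ be the disk concentric with $B_i$ whose radius is smaller by $t\delta$. Put $\wh V_i=B_i(2)$. Each $\wh V_i$ meets $X$, and so do all its pullbacks.

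Let $O_m=\bigcup_{k=1}^mg^{-k}(\wh V)$. We show by induction that the components of $O_m$ have diameter at most $\delta$. For $m=1$ this is (A.1). Suppose it holds for $m$. The disks $\wh V_i$ are more than $4\delta$ apart. So a component of $\wh V\cup O_m$ either is a component of $O_m$ or lies in some $B_i$. In both cases it lies in a disk $D(x,\epsilon)$ with $x\in X$. Since $O_{m+1}=g^{-1}(\wh V\cup O_m)$, the induction step follows from (A.1). This proves (3), and (4) follows from (A.2).

The components of $O=\bigcup_mO_m$ also have diameter at most $\delta$. So the component of $O\cup\bigcup_jB_j(7)$ containing $B_i(7)$ lies in $B_i(5)$, and its boundary is disjoint from $O$. Let $V_i$ be obtained from this component by filling its holes. Then (1) and (2) hold.
\end{proof}

Let $R$ be the first return map of $g$ to $V$.

\begin{lemma}\label{lem:return}
Each component $U$ of the domain of $R$ is mapped properly onto some $V_j$. This branch extends to a proper map $\wh U\to\wh V_j$, where $U\Subset\wh U\subset V$. The extension has degree at most $\deg g$, and its critical values lie in $S$.
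\end{lemma}

\begin{proof}
Let $x\in V$ return first at time $k$, to $V_j$. Let $U\subset\wh U$ be the components of $g^{-k}(V_j)$ and $g^{-k}(\wh V_j)$ containing $x$. By Proposition \ref{prop:puzzle}(2), none of $\wh U,g(\wh U),\dots,g^{k-1}(\wh U)$ meets $\partial V$. So $\wh U\subset V$, while the others are disjoint from $V$. In particular $U$ is a component of the domain of $R$.

Any critical value of $g$ in $g(\wh U),\dots,g^k(\wh U)$ that is the image of a critical point in the preceding set lies within $\delta$ of $X$, or lies in $\wh V_j$. In the first case it belongs to $S\subset V$. So the simply connected domains $g(\wh U),\dots,g^{k-1}(\wh U)$ contain no critical value of $g$, and $g^{k-1}$ is univalent on $\wh U$. This gives the degree bound, and shows that the critical values of the extension are critical values of $g$ in $\wh V_j$. We add the finitely many critical values of $g$ in $\wh V$ to the set $S$; from now on only the finiteness of this enlarged set is used.
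\end{proof}

\section{Fibers and invariant line fields}\label{sec:fibers}

\subsection{Puzzle pieces}

A \emph{piece of level $k$} is a component of $R^{-k}(V)$. Pieces are simply connected, and any two are nested or disjoint. By Lemma \ref{lem:return}, a piece of level $k+1$ is compactly contained in a piece of level $k$.

Let $K(R)$ be the set of points at which all iterates of $R$ are defined. For $x\in K(R)$, let $P_k(x)$ be the piece of level $k$ containing $x$. The \emph{fiber} of $x$ is $\bigcap_kP_k(x)$.

\begin{lemma}\label{lem:entry}
Suppose that the $R$-orbit of $x$ first enters a piece $P$ at time $m\ge0$. Then the component of $R^{-m}(P)$ containing $x$ is mapped onto $P$ with degree at most $\Delta_0:=(\deg g)^{\#S}$.
\end{lemma}

\begin{proof}
Let $Q_i$ be the component of $R^{-i}(P)$ containing $R^{m-i}(x)$. If $Q_i$ meets $Q_j$ with $i<j$, then $Q_j\subset Q_i$, and so $Q_{j-i}\subset P$. This contradicts the choice of $m$. Thus the $Q_i$ are disjoint, and at most $\#S$ of the maps $Q_{i+1}\to Q_i$ are branched.
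\end{proof}

Let $x$ lie in a periodic fiber $\Phi$ of period $p$. The degree of $R^p:P_{k+p}(x)\to P_k(x)$ is non-increasing in $k$, hence eventually constant. We call $\Phi$ \emph{singular} if this constant is at least two. In that case, for large $k$, this map is polynomial-like, and the preimage under it of each $P_{k'}(x)$, $k'\ge k$, is connected. So its filled Julia set is $\Phi$. Every cycle of singular fibers meets $S$. Therefore the singular fibers are finitely many small filled Julia sets $K_1,\dots,K_m$, permuted by $R$, each of diameter less than $\epsilon$.

\begin{proposition}\label{prop:three}
For every $x\in K(R)$, one of the following holds.
\begin{itemize}
\item[(a)] The degree of $R^k$ on $P_k(x)$ is bounded along an infinite sequence of levels $k$.
\item[(b)] The orbit of $x$ enters a singular fiber.
\item[(c)] The orbit of $x$ enters $K(T)$, where $T$ consists of finitely many branches of the first return map to a piece, and $T$ is conjugate near $K(T)$, as in Theorem \ref{thm:known}(2), to a polynomial with a Cantor Julia set.
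\end{itemize}
\end{proposition}

\begin{proof}
Assume that (a) and (b) fail.

\smallskip
\noindent\textbf{Claim.} \emph{For each $\Delta$, the orbit of $x$ meets only finitely many pieces $Q$ such that $R^{\,\mathrm{level}(Q)}$ has degree at most $\Delta$ on $Q$.}

\smallskip
Indeed, let $j$ be the first entry time to such a piece $Q$, and put $k=j+\mathrm{level}(Q)$. By Lemma \ref{lem:entry}, the degree of $R^k$ on $P_k(x)$ is at most $\Delta\Delta_0$. Each value of $k$ arises from finitely many $Q$. So the claim follows from the failure of (a).

Choose $k$ so large that the pieces of level $k-1$ around the $K_i$ are distinct, and that the piece of level $k$ around each $K_i$ lies in the domain of its polynomial-like map. Suppose the orbit of $x$ eventually stayed in these pieces of level $k$. It would then visit them in the order in which $R$ permutes the $K_i$. So it would never escape from a polynomial-like map, and (b) would hold. By the claim, the orbit meets only finitely many pieces of level $k$. Hence it visits infinitely often a piece $P$ of level $k$ that contains no singular fiber.

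The domains of the first return map to $P$ are disjoint pieces compactly contained in $P$. By Lemma \ref{lem:entry}, each is mapped onto $P$ with degree at most $\Delta_0\deg g$. By the claim, the orbit meets only finitely many of them, say $Q_1,\dots,Q_s$. Let $T:\bigcup Q_i\to P$ be the return map. The orbit of $x$ enters $K(T)$. The total degree of $T$ is at least two, since otherwise (a) holds.

Replace $P$ by a Jordan domain $P'\Subset P$ with analytic boundary that contains all $\overline{Q_i}$ and all critical values of $T$. Replace each $Q_i$ by $Q_i\cap T^{-1}(P')$. This does not change $K(T)$, and Theorem \ref{thm:known}(2) now applies. The components of $K(T)$ are fibers. A periodic one containing a critical point of $T$ would be a singular fiber in $P$. So Theorem \ref{thm:known}(3) gives (c).
\end{proof}

\subsection{Proof of Theorem \ref{thm:line}}

\begin{proof}[Proof of Theorem \ref{thm:line}]
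Let $\mu$ be an invariant line field, and suppose $f$ is not a flexible Latt\`es map. Let $x\in\mc J_f$.

First suppose that the $g$-orbit of $x$ eventually avoids $V$. Then it eventually stays at distance at least $2\delta$ from all critical values of $g$. By (A.1), disks of radius $2\delta$ pull back univalently along this part of the orbit. So an iterate of $x$ is conical.

Otherwise an iterate $y$ of $x$ lies in $K(R)$, and we apply Proposition \ref{prop:three} to $y$. Suppose (a) holds, and let $k$ be one of the levels there. If $R^{k+1}(y)\in V_j$, then by Lemma \ref{lem:return} the pullback of $\wh V_j$ along the orbit to $y$ lies in $P_k(y)$ and has bounded degree. Since $\wh V_j\supset D(R^{k+1}(y),2\delta)$, the point $y$ is conical.

By Theorem \ref{thm:known}(1), $\mu$ vanishes almost everywhere on the conical points and their preimages. By Theorem \ref{thm:known}(4), it vanishes almost everywhere on each of the countably many sets $K(T)$ in (c), and on their preimages. Only (b) remains.
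\end{proof}

\section{Random rational maps}\label{sec:random}

From now until the end of \S\ref{sec:exclusion}, the degree $d$ is large. Put
\[
N=1000,\quad \eta=1/N,\quad j_0=4N,\quad L=\log d,\quad \rho=d^{-1/2},\quad \sigma=d^{-1/2-\eta}.
\]
We also fix a large integer $n_0$, independent of $d$ and chosen in \S\ref{sec:exclusion}. The constants $C$ may depend on $n_0$. In contrast, \emph{$O(1)$ in an exponent always denotes a number bounded by an absolute constant.}

\subsection{The Gaussian model}

Let $\mc H_d$ be the space of homogeneous polynomials of degree $d$ on $\C^2$, with the norm from the introduction. Let $F=(P,Q)$ be a standard complex Gaussian vector in $\mc H_d^2$. The law of the induced map $f$ is our volume. The law of $F$ is invariant under unitary maps of $\C^2$ in the source and in the target.

For $x\in\olC$, choose a unitary map $U$ sending $(1,0)$ to a unit vector $\hat x$ over $x$. Write
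\[
F_x(\zeta):=F\big(U(1,\zeta/\sqrt d)\big)=\sum_k\beta_k\,a_k(x)\,\zeta^k,\qquad \beta_k^2=\binom dkd^{-k}.
\]
For fixed $x$, the $a_k(x)$ are independent standard Gaussian vectors in $\C^2$. Another choice of $U$ only changes their phases. Note that $f(x)=[a_0(x)]$. If $y$ is the point with coordinate $\zeta$, then
\begin{equation}\label{eq:norm}
\|F_x(\zeta)\|=(1+|\zeta|^2/d)^{d/2}\|a_0(y)\|.
\end{equation}
The zeros of $\mc W_x:=\det(F_x,F_x')$ are the critical points of $f$. Put $\omega(x)=|\mc W_x(0)|=|\det(a_0,a_1)|$, so that $\|f'(x)\|=\sqrt d\,\omega(x)/\|a_0(x)\|^2$.

\begin{definition}[Regular pairs]
The pair $F$ is \emph{regular} if the following hold for all $x\in\olC$.
\begin{itemize}
\item[(G.1)] $d^{-1/2-\eta/2}\le\|a_0(x)\|\le L$.
\item[(G.2)] $|\det(a_0,a_1)|+|\det(a_0,a_2)|\ge1/d$ at $x$.
\item[(G.3)] $\max_{k\le100}|w(a_k(x))|\ge d^{-1/20}$ for every linear form $w$ on $\C^2$ of norm one.
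\item[(G.4)] For each $c\in\mc C$, the distance from $f^k(c)$ to $\mc C$ is at least $d^{-2}$ for all $1\le k\le n_0$. It is at most $\sigma$ for no more than $j_0$ of these $k$.
\end{itemize}
\end{definition}

Suppose the upper bound in (G.1) holds. By \eqref{eq:norm}, we have $\|F_x\|\le CL$ and $|\mc W_x|\le CL^2$ on $|\zeta|\le2$. When $U$ is rotated so that $x$ moves along a geodesic at unit speed, $F_x$ changes at speed at most $CL\sqrt d$ on $|\zeta|\le1$. So Cauchy's estimates give, for suitable phases and $k\le100$,
\begin{equation}\label{eq:lip}
\|a_k(x)-a_k(y)\|\le CL\sqrt d\,\dist(x,y),\qquad \omega(x)\le CL^2\sqrt d\,\dist(x,\mc C).
\end{equation}

We shall need the following interpolation. Given $x$ and points $y_1,\dots,y_k$, with repetitions allowed, put
\[
\pi=\prod_i\min\{1,\sqrt d\,\dist(x,y_i)\}.
\]
In the coordinate $\zeta$ at $x$, let $p=\prod_i(s_i+t_i\zeta)$, where $|s_i|^2+|t_i|^2=1$ and the $i$-th factor vanishes at $y_i$. As elements of $\mc H_d$, the polynomials $p$ and $\zeta p$ vanish at all $y_i$, and
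\begin{equation}\label{eq:interp}
\|p\|,\ \|\zeta p\|\le C_k,\qquad |p(0)|\ge2^{-k}\pi .
\end{equation}

\begin{proposition}\label{prop:regular}
There is $\alpha>0$, depending only on $n_0$, such that $F$ is regular with probability at least $1-Cd^{-\alpha}$.
\end{proposition}

\begin{proof}
We use Fubini's theorem in the following form. Suppose an event forces all points $y$ in some set of area at least $s$ to have a property, and each fixed $y$ has that property with probability at most $q$. Then the event has probability at most $Cq/s$.

\smallskip
\noindent\textbf{Step 1.} Conditions (G.1)--(G.3).

By subharmonicity and \eqref{eq:norm}, $\|a_0(x)\|^L\le C^Ld\int\|a_0(y)\|^L\,dy$ for every $x$. The expectation of $\|a_0(y)\|^L$ is at most $(CL)^{L/2}$. So the upper bound in (G.1) fails with probability at most $d(C/\sqrt L)^L\le1/d$. In the rest of the proof all events are intersected with this upper bound, so that \eqref{eq:lip} is available.

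Let $s=d^{-1/2-\eta/2}$. If $\|a_0(x)\|<s$, then $\|a_0\|\le CLs$ on $D(x,s/\sqrt d)$. This has probability at most $C(Ls)^4d/s^2=CL^4d^{-\eta}$.

If (G.2) fails at $x$, then both determinants are at most $s=CL^2/d$ on $D(x,d^{-3/2})$. At a fixed point, conditioning on $a_0$ bounds the probability of this by $\mathbb E\min\{1,s^4\|a_0\|^{-4}\}\le Cs^4\log(1/s)$. So (G.2) fails with probability at most $CL^9/d$.

If (G.3) fails at $(x,w)$, then all $101$ numbers are at most $2d^{-1/20}$ for the pairs within distance $1/d$ of $(x,[w])$ in $\olC\times\mathbb P^1$. So (G.3) fails with probability at most $Cd^{4-10}$.

\smallskip
\noindent\textbf{Step 2.} The orbit of a fixed point $x_0$.

Put $x_k=f^k(x_0)$, and reveal the jets $(a_0,a_1)(x_k)$ for $k=0,1,\dots,n_0$ in turn. The jet at $x_k$ determines $x_{k+1}$ and $\omega(x_k)$. Given the earlier jets, each of $P$ and $Q$ is a known polynomial plus a standard Gaussian vector in the subspace of polynomials with double zeros at $x_0,\dots,x_{k-1}$.

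Apply \eqref{eq:interp} with each of these points counted twice. Let $\pi_k=\prod_{i<k}\min\{1,\sqrt d\,\dist(x_k,x_i)\}$. The jets at $x_k$ of $p$ and $\zeta p$ form a triangular matrix with determinant at least $\pi_k^4/C$. So the conditional density of $(a_0,a_1)(x_k)$ on $\C^4$ is at most $C\pi_k^{-16}$.

The jets of norm at most $CL$ for which $[a_0]$ lies in a given disk of radius $s$ and $|\det(a_0,a_1)|\le s'$ have Lebesgue measure at most $CL^8(ss')^2$. If either condition is dropped, the corresponding factor is dropped.

Put $\alpha=\eta/(64n_0)$. Call a time $k\le n_0$ \emph{near} if $x_k$ is within $d^{-1/2}$ of an earlier point of the orbit, and \emph{very near} if it is within $d^{-1/2-\alpha}$. Before the first near time, $\pi_k=1$. Before the first very near time, $\pi_k^{-16}\le d^{\eta/4}$.

Fix $s_0\in(0,1)$. We bound the probability that $\omega(x_0)\le s_0$ and that one of the following happens.
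\begin{itemize}
\item There is a very near time, and the first one is also the first near time. The bound is $CL^{16}s_0^2\,d^{-1-2\alpha}$.
\item There is a very near time, and the first one is preceded by a near time. The bound is $CL^{24}s_0^2\,d^{-1}d^{\eta/4-1}$.
\item There is no very near time, and $\omega(x_k)\le1/d$ for some $1\le k\le n_0$. The bound is $CL^{16}s_0^2\,d^{\eta/4-2}$.
\item There is no very near time, and $\omega(x_k)\le d^{-\eta/2}$ for at least $j_0$ values $1\le k\le n_0$. The bound is $CL^8s_0^2\,(CL^8d^{\eta/4-\eta})^{j_0}\le s_0^2d^{-2}$.
\end{itemize}
The total is at most $CL^{16}s_0^2d^{-1-2\alpha}$.

\smallskip
\noindent\textbf{Step 3.} Condition (G.4).

Assume (G.1), so that $\|f'\|\le d^2$. Let $h=d^{-2n_0-2}$. Suppose (G.4) fails for $c$, and let $x_0\in D(c,h)$. Then $\dist(x_k,f^k(c))\le d^{-2}$ for $k\le n_0$. By \eqref{eq:lip}, we have $\omega(x_0)\le s_0:=CL^2\sqrt d\,h$, and one of the four events above occurs. Hence (G.4) fails with probability at most $CL^{16}s_0^2d^{-1-2\alpha}/h^2\le Cd^{-\alpha}$.
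\end{proof}

\subsection{Geometry of regular maps}

\begin{lemma}\label{lem:geom}
Let $F$ be regular.
\begin{enumerate}
\item Each component of the preimage of a disk of radius at most $d^{-1/4}$ has diameter at most $\sigma$ and degree at most $N$.
\item If $D$ is a simply connected domain in a disk of radius $\rho$, then the components of $f^{-1}(D)$ are simply connected.
\item The critical points are simple, and $\|f'(x)\|\ge d^{-4}\dist(x,\mc C)$ for all $x$. If $\dist(x,\mc C)>\sigma$, then $\|f'(x)\|\ge d^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r=d^{-\eta}$. By (G.3) and Cauchy's estimates, for every $x$ and $w$,
\begin{equation}\label{eq:flat}
\max_{|\zeta|\le r}|w(F_x(\zeta))|\ge d^{-1/20}r^{100}/C\ge d^{-1/5}.
\end{equation}

(1) Let $W$ be such a component and $x\in W$. Let $w$ vanish over the center of the disk, and put $h=w\circ F_x$. Then $|h|\le CLd^{-1/4}$ on $W\cap\{|\zeta|\le r\}$. Suppose $W$ is not contained in $\{|\zeta|<r\}$. Then it contains points $\zeta_j$ with $|\zeta_j|=jr/N$ for $0\le j<N$. On $|\zeta|\le r$, the function $h$ differs from its Taylor polynomial of degree $N-1$ by at most $CLr^N=CL/d$. Lagrange interpolation at the $\zeta_j$ then gives $|h|\le CLd^{-1/4}$ on this disk, contrary to \eqref{eq:flat}. So $W\subset\{|\zeta|<r\}$ for each $x\in W$, and $\diam W\le\sigma$.

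If $h$ had $N$ zeros in $|\zeta|<r$, then $|h|\le CLr^N$ there, which again contradicts \eqref{eq:flat}. This bounds the degree.

(2) Rotate the target so that the disk is centered at $0$, and write $f=P_x/Q_x$ with $x$ in the given component. A Jordan curve in that component bounds a domain $G\subset\{|\zeta|<r\}$. Suppose $Q_x$ vanishes at some $\zeta_0\in G$. Then $|Q_x|\le CLr$ on $\partial G$, and so $|P_x|\le CL\rho r$ on $\partial G$. By the maximum principle, $\|F_x(\zeta_0)\|\le CLd^{-1/2-\eta}$. This contradicts (G.1). So $f$ omits $\infty$ on $G$, and Lemma \ref{lem:basic}(3) applies.

(3) We have $\|f'(x)\|\ge\omega(x)$, so for the first inequality we may assume $\omega(x)\le d^{-3}$. Then $|\mc W_x'(0)|\ge1/(2d)$ by (G.2). In particular the critical points are simple. By Rouch\'e's theorem, $\mc W_x$ has a zero with $|\zeta|\le4d\,\omega(x)$, and the first inequality follows.

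If $\dist(x,\mc C)>\sigma$, then by (1) the disk $D(f(x),d^{-1/4})$ pulls back univalently to $x$. Now use Lemma \ref{lem:basic}(2).
\end{proof}

\section{Exclusion of parameters}\label{sec:exclusion}

We shall choose an absolute constant $A\ge3$ at the end of this section. The integer $n_0$ is then taken large in terms of $A$, and $d$ is taken large in terms of $n_0$. Put
\[
\delta_k=d^{-2}\quad(1\le k\le n_0),\qquad \delta_k=(dk)^{-A}\quad(k>n_0).
\]
We say that $F$ satisfies $(R_n)$ if it is regular and $\dist(f^k(c),\mc C)\ge\delta_k$ for all $c\in\mc C$ and $1\le k\le n$. Every regular pair satisfies $(R_{n_0})$.

\subsection{Shrinking of pullbacks}

Put $N_0=N^{j_0+2}$.

\begin{lemma}\label{lem:shrink}
Let $n>n_0$ and assume $(R_{n-1})$. Let $m\le n$. Every pullback of depth $m$ of a disk of radius $\rho$ is simply connected and has degree at most $N_0\max\{1,\sqrt{m/n_0}\}$. If $m\ge n_0$, its diameter is at most $d^{-\sqrt m}$.
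\end{lemma}

\begin{proof}
We use induction on $m$. Let $W_0,W_1,\dots,W_m$ be successive pullbacks of the disk $W_0$. By Lemma \ref{lem:geom}, each $W_k$ with $k\ge1$ is simply connected and has diameter at most $\sigma$. Call $k\ge1$ a \emph{hit} if $W_k$ contains a critical point. The map $W_k\to W_{k-1}$ has degree at most $N$ at a hit, and degree one otherwise.

Suppose $k<k'$ are hits, and let $c'\in W_{k'}$ be critical. Then
\[
\dist(f^{k'-k}(c'),\mc C)\le\diam W_k.
\]
Taking for $k'$ the last hit in $[1,n_0]$, we see from (G.4) that this interval contains at most $j_0+1$ hits. If $k>n_0$, the inductive hypothesis gives $\delta_{k'-k}\le d^{-\sqrt k}$. Since $n_0$ is large, $(dN^2k)^{-A}>d^{-\sqrt k}$, and so $k'>N^2k$. Thus, for $m>n_0$, the number $h$ of hits in $(n_0,m]$ satisfies $N^{h}\le N\sqrt{m/n_0}$. This proves the degree bound.

Now let $m\ge n_0$, and let $x\in W_m$ be a preimage of the center of $W_0$. For $i\le m$, let $W^i\ni x$ be the pullback of depth $i$ of $D(f^i(x),\rho)$. Thus $W^m=W_m$. Since $f^i(W^{i+1})\subset D(f^i(x),\sigma)$, Lemma \ref{lem:basic}(1) gives an annulus in $W^i$ around $W^{i+1}$ of modulus at least $\eta L/(2\pi\Delta)$. Here $\Delta=N_0\sqrt{m/n_0}$. Adding these $m$ moduli, we get
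\[
\diam W_m\le C\rho\,d^{-\eta m/\Delta}\le d^{-\sqrt m},
\]
provided $n_0\ge(N_0/\eta)^2$.
\end{proof}

For a critical point $c$, write $z_k=f^k(c)$. Fix a chart at each $z_k$. Let $\lambda_k$ be the derivative of $f$ at $z_k$ in these charts, and put $\Lambda_k=\lambda_1\cdots\lambda_{k-1}$, with $\Lambda_1=1$. By (G.4) and Lemma \ref{lem:geom}(3),
\begin{equation}\label{eq:initial}
|\Lambda_k|\ge d^{k/4-O(1)}\qquad(k\le n_0).
\end{equation}

\begin{lemma}\label{lem:univalent}
Assume $(R_{n-1})$, and let $n_0<m\le n$. Put $u=\log(dm)/\log d$.
\begin{enumerate}
\item The disk $D(z_m,d^{-2N_0Au^2})$ pulls back univalently to $z_1$, and $|\Lambda_m|\ge d^{\sqrt m/2}$.
\item If $\dist(z_m,\mc C)<\delta_m$, then $D(z_m,(dm)^{-3})$ pulls back univalently to $z_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r<\rho$. Suppose that the pullback $W\ni z_{m-i}$ of $D(z_m,r)$ contains a critical point $c'$, where $1\le i<m$. Then $\diam W\ge\delta_{m-i}\ge d^{-Au}$. So Lemma \ref{lem:shrink} gives
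\begin{equation}\label{eq:i}
i\le\max\{n_0,A^2u^2\}.
\end{equation}

(1) We may assume $n_0\ge A^2$. By \eqref{eq:i}, the pullback of $D(z_m,\rho)$ containing $W$ has degree at most $N_0u$. By Lemma \ref{lem:basic}(1), $d^{-Au}\le\diam W\le(r/\rho)^{1/(N_0u)}$. Hence $r>d^{-2N_0Au^2}$, which proves the univalence. By Lemmas \ref{lem:basic}(2) and \ref{lem:shrink},
\[
|\Lambda_m|\ge\tfrac12d^{\sqrt{m-1}-2N_0Au^2}\ge d^{\sqrt m/2},
\]
because $u\le1+\log_2m$ and $m>n_0$ is large.

(2) Take $r=(dm)^{-3}$. Since $f^i(c')\in D(z_m,r)$, we get $\delta_i\le r+\delta_m\le2(dm)^{-3}$. This is false if $i\le n_0$. If $i>n_0$, then $u>\sqrt{n_0}/A$ by \eqref{eq:i}. So $u$ is large in terms of $A$, and $\delta_i\ge(dA^2u^2)^{-A}\ge d^{-u}=(dm)^{-1}$. This is again a contradiction.
\end{proof}

\subsection{Dependence on the parameter}

In this subsection up to Lemma \ref{lem:param}, $f$ may be any map with simple critical points, given by a pair $F$. For small $H\in\mc H_d^2$, let $f_H$ be the map given by $F+H$. Let $\Gamma\ge100$ be a number with the following properties.
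\begin{itemize}
\item[(i)] In charts at any $x$ and $f(x)$, for $|u|,\|H\|\le1/\Gamma$, we have
\[
|f_H(u)-\lambda u-b(H)|\le\Gamma(|u|+\|H\|)^2,
\]
where $b$ is linear and $|\lambda|,\|b\|\le\Gamma$.
\item[(ii)] For $\|H\|\le1/\Gamma$, the critical points remain simple, and their continuations $c(H)$ satisfy $\dist(c(H),c)\le\Gamma\|H\|$.
\item[(iii)] $\|f'(x)\|\ge\dist(x,\mc C)/\Gamma$ for all $x$.
\item[(iv)] $\sum_{k\le n}|\Lambda_k|^{-1}\le\Gamma$.
\end{itemize}
Let $b_k$ be the form $b$ at $z_k$, and put
\[
\tau_n=\sum_{k=1}^n b_{k-1}/\Lambda_k .
\]
Let $u_k(H)$ be the point $f_H^k(c(H))$ read in the chart at $z_k$.

\begin{lemma}\label{lem:param}
Suppose $D(z_n,r)$, with $r<1$, pulls back univalently to $z_1$ through domains of diameter at most $1$. Put $\Theta=\Gamma^{10}n|\Lambda_n|/r$. If $\|H\|\le1/\Theta$, then
\[
|u_n(H)/\Lambda_n-\tau_n(H)|\le\Theta\|H\|^2 .
\]
\end{lemma}

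\begin{proof}By Lemma \ref{lem:basic}(2), $\dist(z_k,\mc C)\ge r|\Lambda_k|/(8|\Lambda_n|)$ for $1\le k<n$. So (iii) gives
\begin{equation}\label{eq:dist}
|\Lambda_k|/|\lambda_k|\le8\Gamma|\Lambda_n|/r.
\end{equation}
We show by induction that $|u_k/\Lambda_k-\tau_k(H)|\le(k/n)\Theta\|H\|^2$. For $k=1$ this follows from (i) and (ii), since $\lambda_0=0$ and $|\Lambda_n|\ge1/\Gamma$.

Suppose it holds for some $k<n$. As $\|\tau_k\|\le\Gamma^2$ and $|\Lambda_k|\ge1/\Gamma$, we have $|u_k|+\|H\|\le3\Gamma^2|\Lambda_k|\|H\|$. This is at most $1/\Gamma$ by \eqref{eq:dist}. So (i) applies. After division by $\Lambda_{k+1}$, the new error is at most
\[
9\Gamma^5\|H\|^2|\Lambda_k|/|\lambda_k|\le\Theta\|H\|^2/n.\qedhere
\]
\end{proof}

Suppose $F$ satisfies $(R_{n-1})$. Then we can take $\Gamma=d^{O(1)}$. Indeed, (i) and (ii) follow from (G.1), (G.2) and Cauchy's estimates. Property (iii) is Lemma \ref{lem:geom}(3), and (iv) follows from \eqref{eq:initial} and Lemma \ref{lem:univalent}(1).

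\begin{lemma}\label{lem:trans}
If $n>n_0$ and $(R_{n-1})$ holds, then $\|\tau_n\|\ge d^{-O(1)}$.
\end{lemma}

\begin{proof}
We have $|b_k(H)|=|\det(F(\hat z_k),H(\hat z_k))|/\|F(\hat z_k)\|^2$. Let $k_0\le\sqrt{n_0}$. Take $p$ as in \eqref{eq:interp}, for $x=c$ and the points $z_1,\dots,z_{k_0}$. Let $H=pe$, where $e\in\C^2$ is a unit vector orthogonal to $F(\hat c)$. Then $b_k(H)=0$ for $1\le k\le k_0$, and (G.4) gives
\[
|b_0(H)|\ge d^{-\eta k_0-2j_0}/(CL).
\]
By \eqref{eq:initial} and Lemma \ref{lem:univalent}(1), the other terms of $\tau_n(H)$ add up to at most $Cd^{O(1)-k_0/4}$. Since $\eta<1/4$, the first term dominates when $k_0$ is a sufficiently large absolute constant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:volume}}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
For $n>n_0$, let $E_n$ be the set of pairs that satisfy $(R_{n-1})$ but not $(R_n)$. We show that $E_n$ has probability at most $(dn)^{-2}$.

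Let $F\in E_n$. There are critical points $c,c'$ with $\dist(z_n,c')<\delta_n$. By Lemma \ref{lem:univalent}(2), we may apply Lemma \ref{lem:param} with $r=(dn)^{-3}$. Fix an orthonormal basis of $\mc H_d^2$. By Lemma \ref{lem:trans}, some basis vector $e$ has $|\tau_n(e)|\ge d^{-O(1)}$.

Let $\phi(t)=u_n(te)-c'(te)$, read in the chart at $z_n$. The speed of $c'$ is at most $d^{O(1)}$, whereas $|\Lambda_n|\ge d^{\sqrt{n_0}/2}$. Hence there is $s=s(F)=(dn)^{-O(1)}/|\Lambda_n|$, with $s\le1/d$, such that
\[
|\phi(t)-\Lambda_n\tau_n(e)t|\le2\delta_n+\tfrac12|\Lambda_n\tau_n(e)t|\qquad(|t|\le s).
\]
Put $\theta=(dn)^{O(1)-A}$, with a suitable absolute constant in the exponent. If $A$ is large, Rouch\'e's theorem shows that $\phi$ has exactly one zero in $|t|<s$, and that this zero satisfies $|t|\le\theta s$.

Now fix $e$ and a complex line $\mc L\subset\mc H_d^2$ parallel to $e$. Consider those $F\in E_n\cap\mc L$ for which $e$ can be chosen above. To each of them we have assigned a \emph{solution} $\mathbf p$. It consists of a point $F_{\mathbf p}\in\mc L$ and two of its critical points which satisfy $f^n(c)=c'$. Let $s_{\mathbf p}$ be the supremum of $s(F)$ over the $F$ assigned to $\mathbf p$. These $F$ lie within $\theta s_{\mathbf p}$ of $F_{\mathbf p}$. On the disk in $\mc L$ of radius $s_{\mathbf p}/2$ about $F_{\mathbf p}$, the two critical points continue holomorphically, and the relation between them holds only at the center.

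Let $D_{\mathbf p}$ be the concentric disk of radius $s_{\mathbf p}/8$. Suppose that $D_{\mathbf p}$ and $D_{\mathbf p'}$ share a point at which the two continued pairs of critical points agree, and that $s_{\mathbf p}\ge s_{\mathbf p'}$. Then the pairs agree on $D_{\mathbf p'}$, and so $\mathbf p'=\mathbf p$. Hence no point lies in more than $(2d-2)^2$ of the disks $D_{\mathbf p}$.

The Gaussian density varies by a bounded factor on each $D_{\mathbf p}$, since $\|F\|\le L\sqrt{d+1}$ by (G.1). So the set under consideration has Gaussian measure at most $Cd^2\theta^2$ in $\mc L$. Integrating over $\mc L$ and summing over $e$, we find that $E_n$ has probability at most $Cd^3\theta^2$. We now fix $A$ so that this is at most $(dn)^{-2}$.

By Proposition \ref{prop:regular}, all the conditions $(R_n)$ hold with probability at least $1-Cd^{-\alpha}$. Then (T.2) holds, and (T.1) and (T.3) follow from Lemmas \ref{lem:shrink} and \ref{lem:univalent}(1). Finally, the maps for which two of the points $f^k(c)$ coincide lie in countably many proper subvarieties, and so have volume zero.
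\end{proof}

\section{Approximation by hyperbolic maps}\label{sec:approx}

Let $f$ be tame, of any fixed degree, with critical points $c_1,\dots,c_{2d-2}$. We use the notation of \S\ref{sec:exclusion}, with a superscript $j$ for the orbit of $c_j$. Constants may now depend on $f$.

By (T.1), (T.3) and Lemma \ref{lem:basic}(2), we have $|\Lambda_n^j|\ge e^{\sqrt n/2}$ for large $n$. So one number $\Gamma$ satisfies (i)--(iv) for all $n$, and $\tau_n^j$ converges to a linear form $\tau^j$.

\begin{lemma}\label{lem:rank}
The forms $\tau^1,\dots,\tau^{2d-2}$ are linearly independent.
\end{lemma}

\begin{proof}
We first note that $f$ has no invariant line field. By Theorem \ref{thm:open}, it is admissible at some scale $\epsilon<\rho$. A set $K_i$ from Theorem \ref{thm:line} is connected, periodic and of diameter less than $\rho$. By (T.1) it would be a point, which is impossible. So there are no sets $K_i$. Also $f$ is not a Latt\`es map, as its critical orbits are infinite.

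The first variations $\dot f$ of $f$ are all the holomorphic sections of $f^*T\olC$, a line bundle of degree $2d$. For a continuous vector field $v$ on $\olC$, put
\[
\nu^j(v)=\sum_{k\ge1}v(z_k^j)/\Lambda^j_k,
\qquad\text{and recall that}\qquad
\tau^j(\dot f)=\sum_{k\ge1}\dot f(z^j_{k-1})/\Lambda^j_k ,
\]
all vectors being read in the chosen charts.

Suppose $\sum_j\xi_j\tau^j=0$, and let $\nu=\sum_j\xi_j\nu^j$. This is a finite measure with values in covectors. Taking $\dot f=v\circ f$ shows that $\nu$ annihilates every holomorphic vector field $v$. So, by the Cauchy transform, there is an integrable quadratic differential $q$ with
\[
\int q\,\bar\partial v=\nu(v)
\]
for all smooth $v$. By approximation, this also holds for Lipschitz $v$.

Let $v$ be smooth. Choose $\dot f$ with $\dot f(c_j)=v(z_1^j)$ for all $j$, which is possible because $2d-2\le2d+1$. Put $\tilde v=(Df)^{-1}(v\circ f-\dot f)$. As the critical points are simple, $\tilde v$ is Lipschitz, and $\bar\partial\tilde v=f^*\bar\partial v$. Shifting the index in the sums gives $\nu^j(\tilde v)=\nu^j(v)-\tau^j(\dot f)$. Therefore
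\[
\int f_*q\,\bar\partial v=\int q\,\bar\partial\tilde v=\nu(\tilde v)=\nu(v)=\int q\,\bar\partial v .
\]
So $f_*q-q$ is holomorphic on $\olC$, and hence zero.

Let $\mu=\bar q/|q|$ on $Y=\{q\ne0\}$, and $\mu=0$ elsewhere. Then $\int|q|=\int q\mu=\int q\,f^*\mu$, so $f^*\mu=\mu$ almost everywhere on $Y$. If $Y$ had positive area, pulling back $\mu$ would give an invariant line field on $\bigcup_kf^{-k}(Y)\subset\olC=\mc J_f$. Thus $q=0$, and $\nu=0$. Since the points $z_k^j$ are distinct, all $\xi_j$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
By Lemma \ref{lem:rank}, there is a linear map $t\mapsto H(t)$ from $\C^{2d-2}$ to $\mc H_d^2$ with $\tau^j(H(t))=t_j$. Let $M$ be large, and put $\kappa=\exp(-(\log\log M)^3)$. All asymptotic notation below refers to $M\to\infty$. We work on the polydisk
\[
\Pi=\{t:\ |t_j|\le\kappa/M\text{ for all }j\}.
\]

\smallskip
\noindent\textbf{Step 1.} Move the critical orbits.

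Let $n_j$ be the first time with $|\Lambda^j_{n_j}|\ge M$. Then $|\Lambda^j_{n_j}|\le\Gamma M$, and $n_j\to\infty$ with $n_j=O(\log^2M)$. By (T.3), Lemma \ref{lem:param} applies with $r\ge\exp(-O((\log\log M)^2))$. Thus $\Theta=o(M/\kappa)$. Since $\tau_n^j\to\tau^j$, we obtain
\begin{equation}\label{eq:move}
u^j_{n_j}(H(t))/\Lambda^j_{n_j}=t_j+o(\kappa/M)\qquad\text{uniformly on }\Pi.
\end{equation}

\smallskip
\noindent\textbf{Step 2.} Choose the targets.

As $\mc J_f=\olC$, a fixed iterate of $f$ maps every disk of radius $\rho$ onto $\olC$. So by (T.1) there are $m=O((\log\log M)^6)$ and points $y_j\in f^{-m}(c_j)$ within distance $\kappa^2$ of $z^j_{n_j}$. We may take $m\to\infty$.

By (T.2), the disk $D(c_j,m^{-\gamma})$ contains no critical value of $f^m$. So Lemma \ref{lem:basic}(2) gives $\|(f^m)'(y_j)\|\ge M^{-o(1)}$. The first and second derivatives of $f_H^m$, in the point and in $H$, are at most $C^m=M^{o(1)}$. By Rouch\'e's theorem, for $t\in\Pi$ the equation
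\[
f_{H(t)}^m(y)=c_j(H(t))
\]
has exactly one solution $y_j(t)$ within $M^{-1/2}$ of $y_j$, and it is continuous in $t$. In the chart at $z_{n_j}^j$ we have $y_j(t)=o(\kappa)$.

\smallskip
\noindent\textbf{Step 3.} Close up the orbits.

By \eqref{eq:move}, the continuous map
\[
t\longmapsto\Big(t_j-\big(u^j_{n_j}(H(t))-y_j(t)\big)/\Lambda^j_{n_j}\Big)_j
\]
sends $\Pi$ into itself. By Brouwer's theorem it has a fixed point $t$. For $H=H(t)$ we then have $f_H^{n_j+m}(c_j(H))=c_j(H)$ for every $j$. So all critical points of $f_H$ are periodic, and $f_H\to f$ as $M\to\infty$.
\end{proof}

\end{document}
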